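# Global weak solutions for compressible fluids with non-Newtonian, anisotropic or density-dependent viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global finite-energy weak solutions of the barotropic compressible Navier–Stokes system with a general monotone viscous stress of $q$-growth, for large data with vacuum. There is no Reynolds defect, and the constitutive law holds almost everywhere. The result covers every $\gamma>1$ if $q\ge d$, and every $q>3d/(d+2)$ if $\gamma$ is large enough. The stress may depend on the density. For stresses that are linear in the velocity gradient we obtain the range $\gamma>d/2$, with no smallness condition on the anisotropy and no algebraic relation between density-dependent viscosities.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain, and let $\gamma>1$. We study

$$
\begin{gathered}
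\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho^\gamma=\operatorname{div}S,\\
S\in\mathcal S(\rho,\nabla u),\qquad u|_{\partial\Omega}=0 .
\end{gathered}\tag{1.1}
$$

A constant in front of the pressure can be removed by rescaling.

### 1.1 Known results

**Constant isotropic viscosity.** Weak solutions were constructed by Lions [18], and for $\gamma>3/2$ in three dimensions by Feireisl, Novotný and Petzeltová [14]. Recent preprints reach $\gamma>4/3$ on the torus [17] and $\gamma>9/8$ on $\mathbb R^3$ [19]. These proofs use the effective viscous flux, which is tied to the isotropic Newtonian law.

**Non-Newtonian stress.** Existence is known for potentials of exponential growth with linear pressure (Mamontov [20]), and for singular laws that force $\operatorname{div}u$ to be bounded (Feireisl, Liao and Málek [13]). It is also known for a Stokes approximation [21], for steady flows with $q>3d/(d+2)$ and large $\gamma$ (Burtea and Szlenk [9]), and in one dimension (see [7]).

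For general laws $S\in\partial F(\mathbb Du)$, Abbatiello, Feireisl and Novotný [2] introduced *dissipative solutions*, and Basarić [3] selected a semiflow among them. These solutions contain an unknown measure in the momentum equation, and they need not satisfy the constitutive law pointwise. The existence of weak solutions in several dimensions is recorded as open in [1] and [7], both from 2026.

**Anisotropic linear stress.** Bresch and Jabin [6] treat tensors close to isotropic ones, for large $\gamma$. Bresch and Burtea treat the Stokes approximation [4] and steady flows [5].

**Density-dependent viscosity.** The multidimensional results for general large data require either a constant shear viscosity [22] or the Bresch–Desjardins relation between the two viscosities [8, 23].

### 1.2 Results

Let $1<q<\infty$. A prime on an exponent denotes its conjugate, and $G^\circ$ is the trace-free symmetric part of a matrix $G$. Put
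$$\omega(r,s)=\frac{|r-s|}{1+r+s},\qquad P(r)=\frac{r^\gamma}{\gamma-1}.$$
We assume that there is a constant $L$ such that, for all $\Sigma\in\mathcal S(r,G)$ and $\Sigma_1\in\mathcal S(r_1,G_1)$:

- **(S1)** For each $r\ge0$, $\mathcal S(r,\cdot)$ is a maximal monotone operator on $\mathbb R^{d\times d}$ with nonempty values.
- **(S2)** $|\Sigma|\le L(1+|G|)^{q-1}$ and $\Sigma:G\ge L^{-1}|G^\circ|^q-L$.
- **(S3)** $(\Sigma-\Sigma_1):(G-G_1)\ge-L(1+|G_1|)^q\,\omega(r,r_1)^2$.

If $\mathcal S$ does not depend on the density, (S3) follows from (S1).

A **weak solution** with data $(\rho_0,m_0,E_0)$ is a triple $(\rho,u,S)$ on $(0,\infty)\times\Omega$ with the following properties.

1. On bounded time intervals, $0\le\rho\in C_wL^\gamma$, $\rho u\in C_wL^{2\gamma/(\gamma+1)}$, $\rho|u|^2\in L^\infty L^1$, $u\in L^qW^{1,q}_0$ and $S\in L^{q'}L^{q'}$. The initial values of $\rho$ and $\rho u$ are $\rho_0$ and $m_0$.
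2. The momentum equation holds in distributions, and $S\in\mathcal S(\rho,\nabla u)$ a.e.
3. The continuity equation holds with test functions in $C^1_c([0,\infty)\times\overline\Omega)$. So does
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)=-(\rho b'(\rho)-b(\rho))\operatorname{div}u,\qquad b(\rho)|_{t=0}=b(\rho_0),\tag{1.2}$$
for every $b\in C^1[0,\infty)$ that is constant near infinity.
4. With $E=\int_\Omega\big(\frac12\rho|u|^2+P(\rho)\big)$, for all $0\le\psi\in C_c^1[0,\infty)$,
$$-\int_0^\infty\psi'E+\int_0^\infty\psi\int_\Omega S:\nabla u\le\psi(0)E_0.\tag{1.3}$$

**Theorem 1.** *Assume (S1)–(S3), $\gamma>1$, and one of the following conditions:*

**(A)** $\ \dfrac1q-\dfrac1d<\dfrac1{2\gamma'q'}$; *equivalently,* $q>\dfrac{3d}{d+2}$ *and* $\gamma>\dfrac{d(q-1)}{(d+2)q-3d}$.

**(B)** *$q=2$, each $\mathcal S(r,\cdot)$ is a linear map, and $\gamma>d/2$.*

*Then (1.1) has a weak solution for all $\rho_0\ge0$ and $m_0$ with*
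$$E_0:=\int_\Omega\Big(\frac{|m_0|^2}{2\rho_0}+P(\rho_0)\Big)<\infty .$$

Condition (A) holds for every $\gamma>1$ when $q\ge d$. In three dimensions it reads $q>9/5$ and $\gamma>3(q-1)/(5q-9)$.

**Examples.**

(i) Let $\mathcal S=\partial F(\mathbb Du)$, where $F$ is convex on symmetric matrices and $c|D^\circ|^q-C\le F(D)\le C(1+|D|^q)$. This includes power-law, Bingham and Herschel–Bulkley fluids. Under (A), the models of [1, 2, 3] with such $F$ therefore have solutions with zero Reynolds stress.

(ii) Let $\mathcal S=\mathbb AG$, where $\mathbb A$ is any constant tensor with $\mathbb AG:G\ge c|G^\circ|^2$. Then (B) applies, however large the anisotropy.

(iii) Let $\Phi(D)=(\kappa^2+|D|^2)^{(q-2)/2}D$ with $\kappa\ge0$, and
$$\mathcal S(r,G)=\mu(r)\Phi(G^\circ)+\eta(r)\Phi(\operatorname{tr}G)I .$$
Suppose that $0<c\le\mu\le C$ and $(1+r)|\mu'|\le C$, and that $\eta$ satisfies the same bounds or vanishes. For $q=2$ this is the Newtonian law with two unrelated density-dependent viscosities.

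To check (S3) in (iii), put $a=\kappa+|G_1^\circ|$ and $h=|G^\circ-G_1^\circ|$. Since $|\mu(r)-\mu(r_1)|\le C\omega$, the shear term is at least $c(a+h)^{q-2}h^2-C\omega a^{q-1}h$. This is nonnegative for large $h/a$, and at least $-C\omega^2a^q$ otherwise. The bulk term is treated in the same way.

The theorem does not cover $\gamma=1$, nonlinear laws outside (A), or viscosities that degenerate or are unbounded as functions of the density.

### 1.3 Structure of the proof

Fix $\beta=q+\gamma+d+4$. For $\delta\ge0$, a **$\delta$-solution** is defined like a weak solution, with the momentum equation replaced by
$$\partial_t((\rho+\delta)u)+\operatorname{div}(\rho u\otimes u)+\nabla(\rho^\gamma+\delta\rho^{\beta-1})=\operatorname{div}\big(S+\delta|\nabla u|^{\beta-2}\nabla u\big).$$
Its momentum is $(\rho+\delta)u$. In (1.3) we add $\delta\big(\frac12|u|^2+\frac{\rho^{\beta-1}}{\beta-2}\big)$ to the energy density and $\delta|\nabla u|^\beta$ to the dissipation.

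**Theorem 2 (compactness).** *Assume (S1)–(S3), and (A) or (B). Let $(\rho_n,u_n,S_n)$ be $\delta_n$-solutions, with $0\le\delta_n\to0$. Suppose that $\rho_{0,n}\to\rho_0$ in $L^1$, $m_{0,n}\to m_0$ in distributions, and $E_{0,n}\to E_0$. Then a subsequence converges weakly to a weak solution with data $(\rho_0,m_0,E_0)$, and $\rho_n\to\rho$ strongly in $L^\gamma((0,T)\times\Omega)$ for every $T$.*

Taking $\delta_n=0$ shows that the set of all weak solutions is sequentially stable.

**Proposition 3.** *Assume (S1)–(S3). Let $\delta>0$, let $\rho_0\in C^\infty(\overline\Omega)$ be strictly positive, and let $u_0\in C_c^\infty(\Omega)$. Then there is a $\delta$-solution with $m_0=(\rho_0+\delta)u_0$ and with $E_0$ equal to the energy of these data.*

Theorem 1 follows from these two statements. Choose smooth $\rho_{0,n}>0$ converging to $\rho_0$ in $L^\gamma$, and $u_{0,n}\in C_c^\infty$ with $\sqrt{\rho_{0,n}}\,u_{0,n}\to m_0/\sqrt{\rho_0}$ in $L^2$. Then choose $\delta_n\to0$ so fast that the additional initial energy tends to zero.

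The proof of Theorem 2 has three parts.

- Section 4 replaces the effective viscous flux by a div–curl identity for the oscillations that are transported by the flow. This identity does not depend on the form of the stress.
- Section 5 shows that the remaining oscillations dissipate no energy. It is needed only in case (A).
- Section 6 uses the resulting sign information to exclude oscillations of the density.

We use several earlier ideas. The commutator form of the effective flux argument is due to Lions [18]. Roots of weak limits of powers of the density were used by Lions and, for anisotropic stresses, by Bresch and Burtea [4]. Dividing a differential inequality by a power of the unknown goes back to Foias, Guillopé and Temam [15]. The approximation scheme is a variant of [14].

## 2. Tools

Fix $T<\infty$ and put $Q=(0,T)\times\Omega$. Subsequences are chosen diagonally in $T$ and are not relabelled. We write $(\nabla u)_{ik}=\partial_ku_i$, sum over repeated indices, and set
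$$\mathcal Lf=\partial_tf+\operatorname{div}(fu),\qquad\mathcal R_{jk}=\partial_j\partial_k\Delta^{-1}.$$
The operator $\Delta^{-1}$ acts on $\mathbb R^d$, after extension by zero. The symbol $L^{1+}$ means $L^r$ for some $r>1$.

Let $T_K(z)=KT_1(z/K)$, where $T_1$ is smooth and concave, $T_1(z)=z$ for $z\le1$, and $T_1(z)=2$ for $z\ge3$. Then $0\le zT_K'\le T_K\le z$, and $T_K$ is nondecreasing in $K$.

Call $b\in C[0,\infty)\cap C^1(0,\infty)$ *admissible* if it is constant near infinity and $zb'(z)\to0$ as $z\to0$. Approximation by $b(\cdot+\varepsilon)$ extends (1.2) to admissible $b$.

We use the following standard facts. Exponents lie in $(1,\infty)$.

**(T1) Korn's inequality.** $\|\nabla v\|_q\le C\|(\nabla v)^\circ\|_q$ for $v\in W_0^{1,q}$. This is the Calderón–Zygmund estimate for the elliptic operator $\operatorname{div}(\nabla v)^\circ$.

**(T2) Bogovskii's operator** [16]. There is a linear operator $\mathcal B$, bounded from $L^r$ to $W_0^{1,r}$ for all $r$, with $\operatorname{div}\mathcal Bf=f-|\Omega|^{-1}\int f$. It vanishes on constants and maps mean-zero $C_c^\infty$ functions to $C_c^\infty$. Moreover $\|\mathcal B\operatorname{div}h\|_r\le C\|h\|_r$, where $\operatorname{div}h$ is the functional $\phi\mapsto-\int h\cdot\nabla\phi$ on $W^{1,r'}(\Omega)$.

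**(T3) The DiPerna–Lions chain rule** [12]. Let $u\in L^qW_0^{1,q}$, $f_i\in L^{q'}(Q)$ and $\mathcal Lf_i=g_i\in L^1(Q)$. If $\Psi$ is $C^1$ with bounded gradient, then
$$\mathcal L\Psi(f)=g_i\,\partial_i\Psi+(\Psi-f_i\partial_i\Psi)\operatorname{div}u .$$
If for some $i$ we only have $\mathcal Lf_i\le g_i$, and $\partial_i\Psi\ge0$, the formula holds with $\le$. All these relations extend to test functions that do not vanish on $\partial\Omega$, because $u/\operatorname{dist}(\cdot,\partial\Omega)\in L^q(Q)$ by Hardy's inequality.

**(T4) Calderón's commutator estimate** [10]. On $\mathbb R^d$, if $1/\ell=1/q+1/r<1$, then
$$\|\nabla(v\,\mathcal R_{jk}f-\mathcal R_{jk}(vf))\|_\ell\le C\|\nabla v\|_q\|f\|_r .$$

**(T5) Lipschitz truncation** (see [11]). For $v\in W_0^{1,q}$ and $\lambda>0$ there is $v^\lambda\in W_0^{1,\infty}$ with
$$|\nabla v^\lambda|\le\lambda,\qquad \lambda^q|\{v^\lambda\ne v\}|+\|\nabla v^\lambda\|_q^q\le C\|\nabla v\|_q^q .$$

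**(T6) Products.** Let $a_n\to a$ in $C_wL^r$ and $v_n\rightharpoonup v$ in $L^qW^{1,\ell}$, where $W^{1,\ell}$ embeds compactly in $L^{r'}$. Then $\int_Q\phi a_nv_n\to\int_Q\phi av$ for $\phi\in C^1(\overline Q)$.

We also use the fundamental theorem on Young measures. It identifies weak limits of equi-integrable compositions, and it gives Fatou's inequality for continuous integrands that are bounded below.

The graph of $\mathcal S$ is closed in $(r,G,\Sigma)$. Indeed, pass to the limit in (S3), with $r_1$ equal to the limiting density, and use maximality.

**Lemma 2.1.** *Let $\varrho\in L^\gamma$, $G\in L^q$ and $\Sigma\in\mathcal S(\varrho,G)$ be random variables with means $\rho,\bar G,\bar\Sigma$. Put $\mathfrak d=\mathbb E[\Sigma:(G-\bar G)]$.*

*(a) We have $\mathfrak d\ge-C(1+|\bar G|)^q\min\{1,\ \rho^{-\gamma}(\mathbb E\varrho^\gamma-\rho^\gamma)\}$, where the minimum is read as $0$ if $\rho=0$.*

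*(b) If $\varrho$ is constant, then $\mathfrak d\ge0$, and $\mathfrak d=0$ implies $\bar\Sigma\in\mathcal S(\rho,\bar G)$.*

*Proof.* For $\Sigma_1\in\mathcal S(\rho,G_1)$, taking expectations in (S3) gives
$$\mathfrak d+(\bar\Sigma-\Sigma_1):(\bar G-G_1)\ge-L(1+|G_1|)^q\,\mathbb E\,\omega(\varrho,\rho)^2 .$$
For (a), take $G_1=\bar G$. Use $\omega\le1$ and the inequality $\big(\frac{z-1}{z+1}\big)^2\le C(z^\gamma-1-\gamma(z-1))$ at $z=\varrho/\rho$. In (b) the right side vanishes, and maximality gives the last claim. ∎

The next lemma is a Gronwall inequality along trajectories.

**Lemma 2.2.** *Let $u\in L^qW_0^{1,q}$, and let $0\le\rho\in L^1(Q)$ satisfy the equation in (1.2). Let $0\le w\in L^{q'}(Q)$ vanish on $\{\rho=0\}$, with*
$$\mathcal Lw\le f\in L^1(Q),\qquad\operatorname*{ess\,lim}_{t\to0}\int_\Omega w(t)=0 .$$
*Suppose that for each $\kappa>0$ there is $0\le g_\kappa\in L^1(Q)$ such that $\rho f\le g_\kappa w$ on $\{\rho>\kappa\}$. Then $w=0$.*

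*Proof.* Let $K>2\kappa$ and $r=T_K(\rho)$. Then $\mathcal Lr=h\operatorname{div}u$ with $0\le h\le r1_{\rho>K}$. Take a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and set
$$\Psi(r,w)=\chi(r/\kappa)\,\frac{rw}{w+\varepsilon r}.$$
The fraction is homogeneous of degree one, so $|\Psi-r\Psi_r-w\Psi_w|\le C\kappa$. Also $\Psi\le w/\varepsilon$ and $\Psi_w\ge0$, and $0\le r\Psi_r\le w/\varepsilon$ on $\{\rho>K\}$. By (T3), for a.e. $t$,
$$\int_\Omega\Psi(t)\le C\kappa\int_Q|\operatorname{div}u|+\frac1\varepsilon\int_{\{\rho>K\}}w|\operatorname{div}u|+\int_{\{\rho>\kappa\}}g_\kappa\frac{\varepsilon rw}{(w+\varepsilon r)^2}.$$
Let $K\to\infty$, then $\varepsilon\to0$, then $\kappa\to0$. Dominated convergence gives $\int_\Omega\rho1_{w>0}=0$ for a.e. $t$. ∎

## 3. The limit system

Sections 3–6 prove Theorem 2. Both (A) and (B) imply
$$\frac1q-\frac1d<\frac1{2\gamma'}.\tag{3.1}$$
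Thus $W^{1,\ell}$ embeds compactly in $L^{2\gamma'}$ for $\ell\le q$ close to $q$. The exponent $2\gamma'$ is conjugate to $2\gamma/(\gamma+1)$.

The energy inequality, (S2) and (T1) give uniform bounds in all the spaces of the definition. They also give
$$\delta_nu_n\to0\ \text{ in }L^\infty L^2,\qquad\delta_n|\nabla u_n|^{\beta-1}\to0\ \text{ in }L^{\beta'}(Q).$$
By (3.1), $\rho_n|u_n|^2$ is bounded in $L^{1+}(Q)$.

We next derive the usual pressure estimate. Test the momentum equation with $Z=\mathcal Bb(\rho_n)$, where $b=T_K^\vartheta$. This is justified by mollifying in time and approximating $\operatorname{div}Z$ boundedly by mean-zero $C_c^\infty$ functions. Uniformly in $n$ and $K$, the field $Z$ is bounded in $L^\infty W_0^{1,\gamma/\vartheta}$. For small $\vartheta>0$,
$$\partial_tZ=-\mathcal B\operatorname{div}(bu_n)-\mathcal B\big((\rho_nb'-b)\operatorname{div}u_n\big)$$
is bounded in $L^qL^{2\gamma'}$, by (3.1). Hence, for small $\vartheta$, all terms other than the pressure term are bounded. Letting $K\to\infty$ gives
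$$\int_Q(\rho_n^\gamma+\delta_n\rho_n^{\beta-1})\rho_n^\vartheta\le C .$$
So $\rho_n^\gamma$ is bounded in $L^{1+}(Q)$, and $\delta_n\rho_n^{\beta-1}\to0$ in $L^{1+}(Q)$.

Pass to a subsequence with $u_n\rightharpoonup u$ and $S_n\rightharpoonup S$. The equations, the Arzelà–Ascoli theorem and (T6) give
$$\rho_n\to\rho\text{ in }C_wL^\gamma,\qquad(\rho_n+\delta_n)u_n\to\rho u\text{ in }C_wL^{\frac{2\gamma}{\gamma+1}},\qquad\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u\text{ in }L^{1+}.$$

Let $(\varrho,G,\Sigma)$ be random variables distributed according to the Young measure of $(\rho_n,\nabla u_n,S_n)$ at $(t,x)$. Write $\langle\cdot\rangle$ for the expectation. Their means are $\rho,\nabla u,S$, and $\Sigma\in\mathcal S(\varrho,G)$ almost surely. Set
$$p=\varrho^\gamma,\qquad\bar p=\langle p\rangle,\qquad\sigma=\Sigma-pI,\qquad\bar\sigma=\langle\sigma\rangle .$$
Then $\bar p\in L^\infty L^1\cap L^{1+}(Q)$. The limit satisfies the continuity equation and

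$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)=\operatorname{div}\bar\sigma,\tag{3.2}$$

$$\mathcal L\langle b(\varrho)\rangle=-\langle(\varrho b'(\varrho)-b(\varrho))\operatorname{tr}G\rangle\quad\text{for admissible }b,\tag{3.3}$$

$$-\int\psi'\int_\Omega\Big(\tfrac12\rho|u|^2+\langle P(\varrho)\rangle\Big)+\int\psi\int_\Omega\langle\Sigma:G\rangle\le\psi(0)E_0\tag{3.4}$$

for $\psi$ as in (1.3). Since $\rho_{0,n}$ converges strongly, (3.3) remains valid across $t=0$ if we put $\varrho=\rho_0$, $u=0$ and $G=0$ for $t<0$.

## 4. A div–curl identity for slow oscillations

Write $\mathcal L_nf=\partial_tf+\operatorname{div}(fu_n)$. Call a sequence $(f_n)$ of functions on $Q$ **slow** if

- $f_n$ is bounded in $L^\infty L^r$ for every $r<\infty$, and
- $\mathcal L_nf_n$ is bounded in $L^qL^\ell$ for every $\ell<q$.

The sequences $T_K(\rho_n)$ are slow, and so are fixed smooth functions. By (T3), sums, products and arctangents of slow sequences are slow. For products, the chain rule and a truncation give $\mathcal L(fg)=f\mathcal Lg+g\mathcal Lf-fg\operatorname{div}u$.

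Slowness is also preserved by $\mathcal R_{jk}$. By (T3), the equation for $f_n$ holds on $\mathbb R^d$ after extension by zero. Therefore
$$\mathcal L_n\mathcal R_{jk}f_n=\mathcal R_{jk}\mathcal L_nf_n+\operatorname{div}\big(u_n\mathcal R_{jk}f_n-\mathcal R_{jk}(u_nf_n)\big),$$
and (T4) bounds the last term.

Let $\mathcal A$ be the smallest $\mathbb Q$-algebra of sequences that contains $1,t,x_1,\dots,x_d$ and $T_K(\rho_n)$ for $K\in\mathbb N$, and is closed under $\arctan$ and all $\mathcal R_{jk}$. It is countable and consists of slow sequences.

After a further extraction, $(\rho_n,\nabla u_n,S_n)$ and all the members of $\mathcal A$ generate a joint Young measure $\nu_{t,x}$ on $\mathbb R^{\mathbb N}$. Equip $\widehat Q=Q\times\mathbb R^{\mathbb N}$ with the finite measure $d\nu_{t,x}\,dx\,dt$. Each $(f_n)\in\mathcal A$ defines a coordinate function $f$ on $\widehat Q$, and
$$\|f\|_{L^r(\widehat Q)}=\lim_n\|f_n\|_{L^r(Q)}\qquad(r<\infty).$$

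Let $\mathcal F$ be the completed $\sigma$-algebra generated by these coordinates. The variables $t,x,\varrho$ are $\mathcal F$-measurable. Polynomials in the bounded functions $\arctan f$ belong to $\mathcal A$, so $\mathcal A$ is dense in $L^r(\mathcal F)$ for every $r<\infty$. By the norm identity, each $\mathcal R_{jk}$ induces a well-defined bounded operator on $L^r(\mathcal F)$ for $1<r<\infty$. These operators are symmetric, and $\mathcal R_{jj}$ is the identity.

**Lemma 4.1.** *For $f\in\mathcal A$ and all $i,j$, we have $\langle(\sigma-\bar\sigma)_{ik}\,\mathcal R_{kj}f\rangle=0$ a.e. in $Q$.*

*Proof.* Put $z_n=\partial_j\Delta^{-1}f_n$ and $z=\partial_j\Delta^{-1}\langle f\rangle$. Slowness gives $f_n\to\langle f\rangle$ in $C_wL^r$ for all $r$. Hence $z_n\to z$ uniformly on $Q$, and $\nabla z_n\to\nabla z$ in $C_wL^r$. The derivative $\partial_tz_n$ is bounded in $L^qL^{2\gamma'}$. By (T4),
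$$\dot z_n:=\partial_tz_n+u_n\cdot\nabla z_n=\partial_j\Delta^{-1}\mathcal L_nf_n+u_{n,k}\mathcal R_{kj}f_n-\mathcal R_{kj}(u_{n,k}f_n)$$
is bounded in $L^qW^{1,\ell}$ for all $\ell<q$. By (T6), its weak limit is $\dot z=\partial_tz+u\cdot\nabla z$.

Test the $i$-th momentum equation with $\phi z_n$, where $\phi\in C_c^\infty(Q)$. With $\sigma_n=S_n-\rho_n^\gamma I$, we obtain
$$\int\phi\,\sigma_{n,ik}\partial_kz_n=\int\phi\,\rho_nu_{n,i}\dot z_n+\int z_n\big[\rho_nu_{n,i}(\partial_t\phi+u_n\cdot\nabla\phi)-\sigma_{n,ik}\partial_k\phi\big]+o(1).$$
The first term on the right converges by (T6), and the second by uniform convergence of $z_n$. By (3.2) tested with $\phi z$, the limit equals $\int\phi\,\bar\sigma_{ik}\partial_kz$. The left side tends to $\int\phi\langle\sigma_{ik}\mathcal R_{kj}f\rangle$. Since $\partial_kz=\langle\mathcal R_{kj}f\rangle$, the lemma follows. ∎

Define
$$\widetilde G=\mathbb E[G\mid\mathcal F],\qquad\widetilde\Sigma=\mathbb E[\Sigma\mid\mathcal F].$$
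Then $\langle\widetilde G\rangle=\nabla u$ and $\langle\widetilde\Sigma\rangle=S$.

**Proposition 4.2.** *We have $p-\bar p\in L^{q'}(\widehat Q)$, and*
$$\Xi:=\langle(p-\bar p)\operatorname{tr}G\rangle=\langle\widetilde\Sigma:(\widetilde G-\nabla u)\rangle\quad\text{a.e. in }Q.\tag{4.1}$$

*Proof.* Sum Lemma 4.1 over $i=j$. For $f\in\mathcal A$ this gives
$$\Big|\int_{\widehat Q}(p-\bar p)f\Big|=\Big|\int_{\widehat Q}(\Sigma-S)_{ik}\mathcal R_{ki}f\Big|\le C\|f\|_{L^q(\widehat Q)} .$$
Since $p-\bar p\in L^{1+}(\mathcal F)$, density and duality give the first claim.

For matrix fields put $(\mathcal Qf)_{ik}=\mathcal R_{kj}f_{ij}$. The operator $\mathcal Q$ is symmetric, and $\mathcal Q\nabla u_n=\nabla u_n$ because $u_n$ has zero trace. Passing to the limit gives $\int_{\widehat Q}G:\mathcal Qf=\int_{\widehat Q}G:f$ for all matrices $f$ with entries in $\mathcal A$. We may replace $G$ by $\widetilde G$ on both sides. Thus $\mathcal Q\widetilde G=\widetilde G$.

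Lemma 4.1 gives $\langle(\sigma-\bar\sigma):\mathcal Qf\rangle=0$. Since $\sigma-\bar\sigma\in L^{q'}(\widehat Q)$, we may let $f\to\widetilde G$ in $L^q(\mathcal F)$. This yields $\langle(\sigma-\bar\sigma):\widetilde G\rangle=0$. As $p$ and $\widetilde G$ are $\mathcal F$-measurable, that identity is (4.1). ∎

## 5. The energy of the oscillations

In this section we assume (A) and prove the following statement.

**Proposition 5.1.** *For a.e. $t$,*
$$\int_\Omega\langle p^{q'}\rangle\,dx<\infty,\qquad\int_\Omega\langle\sigma:G\rangle\,dx\le\int_\Omega\bar\sigma:\nabla u\,dx .$$

Formally, the inequality follows by testing (3.2) with $u$ and comparing with (3.4). This test is not allowed. We use instead a Lipschitz approximation of $u(t)$ defined by minimization, whose time derivative never enters the calculation.

Throughout the section, integrals without a domain are over $\Omega$ at a fixed time, and $\|f\|_r=(\int\langle|f|^r\rangle)^{1/r}$. We put
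$$g(t)=1+\|G\|_q+\|\Sigma\|_{q'}\in L^1(0,T).$$

### 5.1 Truncations and weighted estimates

Let $\theta=\gamma/(q-1)$, so that $\gamma+\theta=\gamma q'=\theta q$. For $K\ge1$ define
$$p_K=T_K(\varrho)^\gamma,\qquad c_K=T_K(\varrho)^\theta,\qquad W_K(t)=\int\langle p\,c_K\rangle\le CK^\theta,$$
$$P^K=\varrho\int_0^\varrho\frac{z^\gamma-T_K(z)^\gamma}{z^2}\,dz .$$
The function $P-P^K$ is the sum of a linear function and an admissible $b$ with $\varrho b'-b=p_K$. So (3.3), (3.4) and conservation of mass give, in $\mathcal D'(0,T)$,
$$\frac d{dt}\int\Big(\tfrac12\rho|u|^2+\langle P^K\rangle\Big)\le-\int\langle(\Sigma-p_KI):G\rangle .\tag{5.1}$$
Moreover,
$$C^{-1}p\,c_K\le K^\theta P^K+p_Kc_K\le Cp\,c_K .\tag{5.2}$$
By scaling it suffices to check this for $K=1$. In that case both expressions equal $\varrho^{\gamma+\theta}$ for $\varrho\le1$, and both are comparable to $\varrho^\gamma$ for $\varrho\ge1$.

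Let $A\ge1$ be a second parameter, with $A^{q'}\le K^\theta$. Set
$$\lambda=A^{1-q'}K^\theta\ge K^{\theta/q'},\qquad\hat c=A^{1-q'}c_K,\qquad\widehat W=A^{-q'}W_K .$$
Constants below are independent of $K$ and $A$. Directly from the definitions,
$$\hat c\le2^\theta\lambda,\qquad\|\hat c\|_q^q=\|p_K/A\|_{q'}^{q'}\le\widehat W,\qquad\frac\lambda A\|p1_{\varrho>K}\|_1\le\widehat W .\tag{5.3}$$

Condition (A) implies $q>3/2$. It allows us to fix $\epsilon\in(0,\frac12)$ with $\frac32+\epsilon<q$ and
$$\frac1s:=\frac1{2\gamma'q'}-\frac\epsilon q>\max\Big\{0,\frac1q-\frac1d\Big\}.$$
Define
$$\frac q{r_1}=\frac12+\epsilon,\qquad\frac q{r_2}=\frac1{2\gamma'}+\epsilon,\qquad\frac1{a_i}=\frac1{r_i}+\frac1s .$$
Then $r_i>q$ and $\frac1{r_i}+\frac1q<1$. Also $\frac2{a_1}+\frac1{\gamma q'}=1$ and $a_2=2\gamma'$. We use the norms
$$N(f)=\|f\|_{r_1}+\lambda^{-\frac1{2\gamma}}\|f\|_{r_2},\qquad M(v)=\|v\|_{a_1}+\lambda^{-\frac1{2\gamma}}\|v\|_{a_2}.$$

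**Lemma 5.2.** *Let $v$ be a function of $x$, and let $f,h$ be possibly random.*

*(a) $A^{-1}\int\rho|v|^2\le(1+\widehat W)M(v)^2$.*

*(b) If $|f|\le C\lambda$, then $N(f)\le C\lambda^{1/2-\epsilon}(1+\|f\|_q)$.*

*(c) $M(fv)\le CN(f)\|\nabla v\|_q$ for $v\in W_0^{1,q}$, and $M(\mathcal B\langle fh\rangle)\le CN(f)\|h\|_q$.*

*(d) $\lambda M(v-v^\lambda)^2\le C\lambda^{-2\epsilon}(1+\|\nabla v\|_q)^4$ for $v\in W_0^{1,q}$.*

*Proof.* (a) Split $\rho=\langle\varrho1_{\varrho\le K}\rangle+\langle\varrho1_{\varrho>K}\rangle$. By (5.3), the first part has $L^{\gamma q'}$ norm at most $A^{1/\gamma}\widehat W^{1/(\gamma q')}$. The second has $L^\gamma$ norm at most $(A\widehat W/\lambda)^{1/\gamma}$. Apply Hölder's inequality.

(b) Interpolate between $L^q$ and $L^\infty$.

(c) The first bound follows from $W_0^{1,q}\subset L^s$. For the second, put $1/\ell_i=1/r_i+1/q<1$. Then $\|\langle fh\rangle\|_{\ell_i}\le\|f\|_{r_i}\|h\|_q$, and $W_0^{1,\ell_i}\subset L^{a_i}$.

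(d) Write $\lambda(v-v^\lambda)=f\,(v-v^\lambda)$ with $f=\lambda1_{v\ne v^\lambda}$. Apply (b), (c) and (T5). ∎

### 5.2 A minimized relative energy

Let $Z$ be a given field with $Z\in L^\infty W_0^{1,r}$ for all $r<\infty$ and $\partial_tZ\in L^qL^{2\gamma'}$. Define
$$y(t)=1+\min_V\Big\{\frac\lambda{2A}\int\rho|u-Z-V|^2+\|\nabla V\|_q^q\Big\}+A^{-q'}\int\langle K^\theta P^K+p_Kc_K\rangle .$$
The minimum is over $V\in W_0^{1,\infty}$ with $|\nabla V|\le\lambda$. It is attained, by the Arzelà–Ascoli theorem and lower semicontinuity. By (5.2), $1+\widehat W\le Cy$.

For a time-independent $V$, put $U=Z+V$. The continuity equation and (3.2) give
$$\frac d{dt}\int\big(\tfrac12\rho|U|^2-\rho u\cdot U\big)=\int\bar\sigma:\nabla U+\int\rho(U-u)\cdot(\partial_tZ+u\cdot\nabla U).$$
The integrands on the right are polynomials in $(V,\nabla V)$ with coefficients in $L^1(Q)$. Consider the functions
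$$k_V(t)=\frac\lambda A\int\big(\tfrac12\rho|U|^2-\rho u\cdot U\big)+\|\nabla V\|_q^q .$$
Their derivatives have a common integrable bound. All of them are differentiable at each Lebesgue point of the coefficients, viewed as $L^1(\Omega)$-valued functions of time. Hence $k=\min_Vk_V$ is absolutely continuous. At a.e. $t$ we have $k'(t)=k_V'(t)$ for every minimizer $V$ at time $t$, because $k_V-k$ has a minimum there.

Combine this with (5.1) and (3.3), noting that $A^{-q'}K^\theta=\lambda/A$. We find that $y$ has bounded variation and that the singular part of its derivative is nonpositive. Its a.e. derivative satisfies
$$\dot y/\lambda\le I_1+I_2+I_3+I_4+I_5,\tag{5.4}$$
where, for a minimizer $V$ at time $t$,
$$I_1=-\frac1A\int\langle(\Sigma-p_KI):G\rangle,\qquad I_2=\frac1A\int\bar\sigma:\nabla V,\qquad I_3=\frac C{AK^\theta}\int\langle p_Kc_K|G|\rangle,$$
$$I_4=\frac1A\int\bar\sigma:\nabla Z,\qquad I_5=\frac1A\int\rho(U-u)\cdot(\partial_tZ+u\cdot\nabla U).$$

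We have $\|\nabla V\|_q^q\le y$ and $|\nabla V|\le\lambda$. Using (S2), (5.3) and $p\le p_K+p1_{\varrho>K}$, we get
$$I_1+I_2+I_3\le Cgy^2 .\tag{5.5}$$
Since $A^{-1}\int\rho|U-u|^2\le2y/\lambda$, the Cauchy–Schwarz inequality and Lemma 5.2(a)–(c) give
$$|I_5|\le C\lambda^{-1/2}y\,\big(M(\partial_tZ)+gN(\nabla Z)\big)+C\lambda^{-\epsilon}gy^2 .\tag{5.6}$$

Finally, $-1/y$ takes values in $[-1,0]$, and its distributional derivative is at most $\dot y/y^2$. So for $0\le\psi\in C^1[0,T]$,
$$\int_0^T\psi\,\frac{\dot y}{\lambda y^2}\,dt\ge-\frac{C_\psi}\lambda .\tag{5.7}$$

### 5.3 Integrability of the pressure at almost every time

Let $K\in\{2,4,8,\dots\}$ and $A^{q'}\in\{1,2,4,\dots\}$, with $A^{q'}\le K^\theta$. Choose
$$b=c_K-c_{K/2}\ge0,\qquad\hat b=A^{1-q'}b,\qquad Z=\lambda^\epsilon\mathcal B\langle\hat b\rangle,$$
and write $y=y_{K,A}$. We have $\hat b+|\varrho\hat b'|\le C\hat c$. By (3.3), (T2) and Lemma 5.2,
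$$N(\nabla Z)\le C\lambda^{1/2}y,\qquad M(\partial_tZ)\le C\lambda^{1/2}gy .$$
Thus $|I_5|\le Cgy^2$.

To estimate $I_4$, let
$$\Gamma=(\nabla\mathcal B)^*S+|\Omega|^{-1}\int\bar p+(p-\bar p).$$
By Proposition 4.2, $\Gamma\in L^{q'}(\widehat Q)$. We have $\int\bar\sigma:\nabla\mathcal B\langle b\rangle=\int\langle b(\Gamma-p)\rangle$. Therefore
$$I_4\le\lambda^\epsilon A^{-q'}(e_K-w_K),\qquad e_K:=\int\langle b|\Gamma|\rangle,\quad w_K:=W_K-W_{K/2}\ge0 .$$
Now (5.4), (5.5) and (5.7) with $\psi=1$ give
$$\int_0^T\frac{w_K}{A^{q'}y_{K,A}^2}\,dt\le\int_0^T\frac{e_K}{A^{q'}y_{K,A}^2}\,dt+C\lambda^{-\epsilon}.\tag{5.8}$$

We sum (5.8) over $A$ and $K$. The last terms are summable, because $\lambda\ge K^{\theta/q'}$ and there are $O(\log K)$ values of $A$. Next,
$$\sum_A\frac1{A^{q'}y_{K,A}^2}\le C\sum_{j\ge0}\frac{2^j}{(2^j+W_K)^2}\le\frac C{1+W_K}.$$
The partial sums $H_K=e_2+e_4+\dots+e_K$ satisfy
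$$H_K\le\int\langle c_K|\Gamma|\rangle\le\|\Gamma\|_{q'}W_K^{1/q}.$$
Consequently
$$\sum_K\frac{e_K}{1+W_K}\le\|\Gamma\|_{q'}\int_0^\infty\frac{dz}{1+z^q},$$
which is integrable in time. We conclude that
$$\sum_{K,A}\frac{w_K(t)}{A^{q'}y_{K,A}(t)^2}<\infty\quad\text{for a.e. }t .\tag{5.9}$$

Fix such a $t$ with $u(t)\in W_0^{1,q}$. Since $W_K\le CK^\theta$, for each $K$ there is an allowed $A$ with $A^{q'}$ comparable to $1+W_K(t)$. For this choice $\widehat W\le C$. We claim that $y_{K,A}(t)\le C(t)$.

Use the competitor $V=u(t)^\lambda$. By (T5) and Lemma 5.2(a),(d), it is enough to bound $\lambda M(Z)^2$. Since $b$ vanishes for $\varrho\le K/2$, we have $\lambda\hat b\le C\hat c^2$. Lemma 5.2(b),(c) then gives
$$\lambda M(Z)^2\le C\lambda^{2\epsilon-1}N(\hat c)^2\|\hat c\|_q^2\le C .$$
This proves the claim.

By (5.9), $\sum_Kw_K/(1+W_K)<\infty$. The products
$$\prod_{J=2,4,\dots,K}\Big(1-\frac{w_J}{1+W_J}\Big)=\frac{1+W_1}{1+W_K}$$
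therefore stay bounded away from zero. Hence $\sup_KW_K(t)<\infty$, and monotone convergence gives $\int\langle p^{q'}\rangle<\infty$.

### 5.4 End of the proof of Proposition 5.1

Now take $A=1$ and $Z=\varphi\in C_c^\infty(\Omega)$, independent of time. Let $K\to\infty$ through the integers, so that $\lambda=K^\theta\to\infty$. By (5.4)–(5.6),
$$|I_5|\le C_\varphi\lambda^{-\epsilon}gy^2,\qquad\frac{\dot y}{\lambda y^2}\le C_\varphi g .$$
Apply Fatou's lemma to (5.7). Since $\psi\ge0$ is arbitrary,
$$\limsup_{K\to\infty}\frac{\dot y}{\lambda y^2}\ge0\quad\text{for a.e. }t .\tag{5.10}$$

Fix such a $t$ at which also $\|p\|_{q'}<\infty$, and put $\eta=\|\nabla(u(t)-\varphi)\|_q$. Then $W_K(t)$ is bounded. The competitor $(u(t)-\varphi)^\lambda$ and Lemma 5.2(a),(d) show that $y(t)$ stays bounded and that the minimizers satisfy $\limsup\|\nabla V\|_q\le C\eta$. In particular $I_5\to0$.

Since $p|G|$ is integrable at this time, dominated convergence gives $I_3\to0$ and $I_1\to-\int\langle\sigma:G\rangle$. So (5.4) and (5.10) yield
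$$0\le-\int\langle\sigma:G\rangle+\int\bar\sigma:\nabla u+C\|\bar\sigma\|_{q'}\,\eta .$$
Let $\varphi$ range over a countable set that is dense in $W_0^{1,q}$. This proves Proposition 5.1. ∎

## 6. Proof of Theorem 2

**Step 1. The slow variables obey the constitutive law.** We show that
$$\widetilde\Sigma\in\mathcal S(\varrho,\widetilde G)\quad\text{a.e. in }\widehat Q.\tag{6.1}$$
In case (B) this follows from linearity, because $\varrho$ is $\mathcal F$-measurable.

In case (A), Proposition 5.1 says that $\int_\Omega\langle\Sigma:(G-\nabla u)\rangle\le\int_\Omega\Xi$ for a.e. $t$. Together with (4.1), this gives
$$\int_{\widehat Q}\Sigma:(G-\widetilde G)\le0 .$$
Under the conditional law given $\mathcal F$, the variable $\varrho$ is constant. By Lemma 2.1(b), $\mathbb E[\Sigma:(G-\widetilde G)\mid\mathcal F]\ge0$. This conditional expectation must therefore vanish, and the same lemma gives (6.1).

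In both cases, (4.1), (6.1) and Lemma 2.1(a) now imply
$$-\Xi\le C(1+|\nabla u|)^q\rho^{-\gamma}(\bar p-\rho^\gamma)\quad\text{on }\{\rho>0\}.\tag{6.2}$$

**Step 2. Renormalized equations for $\rho$ and $\bar p$.** Let $\alpha\in\{1,\gamma\}$ and $X=\langle\varrho^\alpha\rangle$. Let $B\in C^1[0,\infty)$ be constant near infinity. We claim that
$$\mathcal LB(X)=\big(B(X)-\alpha XB'(X)\big)\operatorname{div}u-(\alpha-1)B'(X)\,\Xi,\tag{6.3}$$
with initial value $B(\rho_0^\alpha)$.

Take $b=T_K^\alpha$ and $X_K=\langle b\rangle$. By (3.3) and (T3),
$$\mathcal LB(X_K)=\big(B(X_K)-X_KB'(X_K)\big)\operatorname{div}u-B'(X_K)\langle(\varrho b'-b)\operatorname{tr}G\rangle .$$
Put $\Lambda=\langle|p-\bar p|^{q'}\rangle^{1/q'}$, which lies in $L^{q'}(Q)$ by Proposition 4.2. The inequality $|b(z)-b(z_1)|\le1+|z^\gamma-z_1^\gamma|$ gives
$$\langle b^{q'}\rangle^{1/q'}\le X_K+1+2\Lambda .$$
Since $B'$ has compact support, the last term in the equation is bounded by $C(1+\Lambda)\langle|G|^q\rangle^{1/q}\in L^1(Q)$. As $K\to\infty$, we have $\varrho b'-b\to(\alpha-1)\varrho^\alpha$. Dominated convergence proves (6.3).

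For $\alpha=1$, (6.3) is the renormalized equation (1.2).

**Step 3. Strong convergence of the density.** Put
$$R=(1+\bar p)^{1/\gamma},\qquad R_0=(1+\rho^\gamma)^{1/\gamma},\qquad w=R-R_0 .$$
The map $z\mapsto(1+z^\gamma)^{1/\gamma}$ is increasing and 1-Lipschitz. Hence
$$0\le w\le\bar p^{1/\gamma}-\rho\le\langle|\bar p-p|^{1/\gamma}\rangle\le1+\Lambda .$$
So $w\in L^{q'}(Q)$. Also $w=0$ on $\{\rho=0\}$, since $\varrho=0$ almost surely there.

Apply (6.3) to $T_K(R)$ and to $T_K(R_0)$, and subtract:
$$\mathcal L\big(T_K(R)-T_K(R_0)\big)=\big(h_K(R)-h_K(R_0)\big)\operatorname{div}u-\tfrac1{\gamma'}T_K'(R)R^{1-\gamma}\,\Xi .$$
Here $h_K(z)=T_K(z)-T_K'(z)(z-z^{1-\gamma})$. These functions are uniformly Lipschitz on $[1,\infty)$, so the first term on the right is dominated by $Cw|\operatorname{div}u|$. Letting $K\to\infty$ gives
$$\mathcal Lw=f:=(R^{1-\gamma}-R_0^{1-\gamma})\operatorname{div}u-\tfrac1{\gamma'}R^{1-\gamma}\,\Xi\in L^1(Q),$$
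with zero initial value. In particular $\int_\Omega w(t)\to0$ as $t\to0$.

We have $|R^{1-\gamma}-R_0^{1-\gamma}|\le(\gamma-1)R_0^{-\gamma}w$ and $\bar p-\rho^\gamma\le\gamma R^{\gamma-1}w$. By (6.2),
$$\rho f\le C\big(|\operatorname{div}u|+\rho^{1-\gamma}(1+|\nabla u|)^q\big)\,w\quad\text{on }\{\rho>0\}.$$
Lemma 2.2 gives $w=0$, that is, $\langle\varrho^\gamma\rangle=\langle\varrho\rangle^\gamma$. By strict convexity, $\varrho=\rho$ almost surely. Since $\rho_n^\gamma$ is equi-integrable, $\rho_n\to\rho$ in $L^\gamma(Q)$.

**Step 4. Identification of the stress.** Now $\Xi=0$. By (4.1) and (6.1), Lemma 2.1(b) applies to $(\rho,\widetilde G,\widetilde\Sigma)$ and gives $S\in\mathcal S(\rho,\nabla u)$ a.e. Equation (3.2) becomes the momentum equation in (1.1). Lemma 2.1(b) also gives $\langle\Sigma:G\rangle\ge S:\nabla u$, so (3.4) implies (1.3). This proves Theorem 2. ∎

## 7. Proof of Proposition 3

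Fix $\delta>0$ and put
$$\pi(r)=r^\gamma+\delta r^{\beta-1},\qquad\Pi(r)=P(r)+\frac{\delta r^{\beta-1}}{\beta-2},\qquad\mathcal S_\delta(r,G)=\mathcal S(r,G)+\delta|G|^{\beta-2}G .$$
Adding a continuous monotone map preserves maximal monotonicity. So $\mathcal S_\delta$ satisfies (S1)–(S3) with exponent $\beta$, and we use Section 2 with that exponent. In this section $S$ denotes the full viscous stress, including the $\delta$-term.

We first solve, for $\varepsilon>0$,
$$
\begin{gathered}
\partial_t\rho+\operatorname{div}j=0,\qquad\partial_t((\rho+\delta)u)+\operatorname{div}(u\otimes j)=\operatorname{div}\sigma,\\
j=\rho u-\varepsilon\nabla\rho,\qquad\sigma=S-\pi(\rho)I,\qquad S\in\mathcal S_\delta(\rho,\nabla u),
\end{gathered}\tag{7.1}
$$
with $u=0$ and zero normal flux $j$ on $\partial\Omega$.

**Lemma 7.1.** *Let $\rho\in L^\infty L^2$, $u\in L^\beta W_0^{1,\beta}$, $j\in L^2(Q)$ and $\sigma\in L^{\beta'}(Q)$ satisfy the first line of (7.1). Then*
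$$\partial_t\big(\tfrac12(\rho+\delta)|u|^2\big)+\operatorname{div}\big(\tfrac12|u|^2j-\sigma^Tu\big)+\sigma:\nabla u=0\tag{7.2}$$
*holds with test functions $\phi\in C_c^1((0,T)\times\overline\Omega)$.*

*Proof.* Put $a=\rho+\delta$, and let a superscript $h$ denote translation in time. Integrate both equations over $(t,t+h)$. Test the momentum equation with $\phi(u+u^h)/2$ and the mass equation with $\phi\,u\cdot u^h/2$. Subtract, using
$$(a^hu^h-au)\cdot(u+u^h)-(a^h-a)\,u\cdot u^h=a^h|u^h|^2-a|u|^2 .$$
Divide by $h$, integrate in $t$, and let $h\to0$. The limit is justified because $\beta>\max\{d,4\}$ gives $u\otimes j\in L^{\beta'}(Q)$ and $u\cdot u^h\to|u|^2$ in $L^2_{\rm loc}H^1$. ∎

**Step 1. Galerkin solutions.** Let $X_k\subset C_c^\infty(\Omega)$ be increasing finite-dimensional spaces that contain $u_0$ and have dense union in $W_0^{1,\beta}$. Replace $\mathcal S$ by its Yosida approximation
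$$\mathcal S^k(r,G)=k\big(G-J_k(r,G)\big),\qquad J_k(r,\cdot)=\big(\mathrm{Id}+k^{-1}\mathcal S(r,\cdot)\big)^{-1},$$
and keep the term $\delta|G|^{\beta-2}G$. We have $\mathcal S^k(r,G)\in\mathcal S(r,J_k(r,G))$ and $|\mathcal S^k|\le L(1+|G|)^{q-1}$. The map $\mathcal S^k$ is Lipschitz in $G$. It is continuous in $r$, since (S3) gives
$$k|J_k(r,G)-J_k(r_1,G)|^2\le L(1+|J_k(r_1,G)|)^q\,\omega(r,r_1)^2 .$$

For $u\in C([0,T];X_k)$, the linear Neumann problem for $\rho$ has a unique solution in $CL^2\cap L^2H^1$, depending continuously on $u$. By the maximum principle, $\rho$ is bounded above and away from zero. As in [14], Schauder's theorem gives a local solution $(\rho_k,u_k)$ of the momentum equation projected on $X_k$. It satisfies
$$\frac d{dt}\int_\Omega\tfrac12(\rho_k+\delta)|u_k|^2=-\int_\Omega\sigma_k:\nabla u_k,\qquad\frac d{dt}\int_\Omega\Pi(\rho_k)\le-\int_\Omega\pi(\rho_k)\operatorname{div}u_k .\tag{7.3}$$
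The sum is the energy inequality. It bounds $u_k$ in $L^\infty L^2\cap L^\beta W_0^{1,\beta}$, $\rho_k$ in $L^\infty L^{\beta-1}$, and $\rho_k|u_k|^2$ in $L^\infty L^1$, uniformly in $k$ and $\varepsilon$. The solution is therefore global. By convexity of $\Pi$, it also satisfies
$$\mathcal L\Pi(\rho)+\pi(\rho)\operatorname{div}u\le\varepsilon\Delta\Pi(\rho)\quad\text{in }\mathcal D'(Q).\tag{7.4}$$

**Step 2. The limit $k\to\infty$.** Test the mass equation with powers of $\rho_k$, and use the bound on $u_k$ in $L^2L^\infty$. For fixed $\varepsilon$, this bounds $\rho_k$ in $L^2H^1$ and in $L^\infty L^r$ for all $r<\infty$. By the Aubin–Lions lemma, $\rho_k\to\rho$ in every $L^r(Q)$ with $r<\infty$.

The momenta converge in $C_wL^{1+}$. By (T6), $\int_Q(\rho_k+\delta)|u_k-u|^2\to0$. Since $u_k$ is bounded in $L^\infty L^2\cap L^\beta L^\infty\subset L^{\beta+2}(Q)$, we obtain
$$u_k\to u\quad\text{in }L^\beta(Q).\tag{7.5}$$
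Thus the equations in (7.1) and the inequality (7.4) pass to the limit, with $S$ the weak limit of the viscous stresses $S_k$.

Compare the first identity in (7.3) with (7.2) for the limit. This gives
$$\int_Q\psi\,S_k:\nabla u_k\to\int_Q\psi\,S:\nabla u\qquad\text{for }\psi\in C_c^\infty(0,T).$$
The Young measure of $(\nabla u_k,S_k)$ is supported in the graph of $\mathcal S_\delta(\rho,\cdot)$, because $J_k(\rho_k,\nabla u_k)-\nabla u_k\to0$ in measure. Fatou's inequality and Lemma 2.1(b) give $S\in\mathcal S_\delta(\rho,\nabla u)$. They also preserve the energy inequality. Call the resulting solution $(\rho_\varepsilon,u_\varepsilon,S_\varepsilon)$.

**Step 3. Bounds uniform in $\varepsilon$.** Testing the mass equation with $\rho_\varepsilon$ gives
$$\varepsilon\int_Q|\nabla\rho_\varepsilon|^2\le C+\int_Q\rho_\varepsilon^2|\operatorname{div}u_\varepsilon|\le C .$$
Hence $\varepsilon\nabla\rho_\varepsilon\to0$ in $L^2(Q)$. The fields $j_\varepsilon$ and $(\rho_\varepsilon+\delta)u_\varepsilon$ are bounded in $L^2(Q)$, and $u_\varepsilon\otimes j_\varepsilon$ is bounded in $L^{\beta'}(Q)$.

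Test the momentum equation with $\mathcal B\rho_\varepsilon$. Its time derivative $-\mathcal B\operatorname{div}j_\varepsilon$ is bounded in $L^2(Q)$, so
$$\delta\|\rho_\varepsilon\|_{L^\beta(Q)}^\beta\le C+C\|\rho_\varepsilon\|_{L^\beta(Q)} .$$
Thus $\rho_\varepsilon$ is bounded in $L^\beta(Q)$, while $\sigma_\varepsilon$ and $\Pi(\rho_\varepsilon)$ are bounded in $L^{\beta'}(Q)$.

**Step 4. The limit $\varepsilon\to0$.** We have $\rho_\varepsilon\to\rho$ in $C_wL^{\beta-1}$. The argument for (7.5) gives $u_\varepsilon\to u$ in $L^\beta(Q)$. Let $(\varrho,G,\Sigma)$ describe the Young measure of $(\rho_\varepsilon,\nabla u_\varepsilon,S_\varepsilon)$.

The limit satisfies the first line of (7.1), with $j=\rho u$ and stress $\bar\sigma=\langle\Sigma-\pi(\varrho)I\rangle$. Since $\rho\in L^\beta(Q)$, (T3) gives (1.2). After a truncation it also gives $\mathcal L\Pi(\rho)=-\pi(\rho)\operatorname{div}u$.

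Apply Lemma 7.1 both before and after the limit. The kinetic energies and the fluxes converge in distributions. Therefore
$$\sigma_\varepsilon:\nabla u_\varepsilon\to\bar\sigma:\nabla u\quad\text{in }\mathcal D'(Q).$$
Put $\Theta=\langle\Pi(\varrho)\rangle-\Pi(\rho)\in L^{\beta'}(Q)$ and $\mathfrak d=\langle\Sigma:(G-\nabla u)\rangle$. In (7.4), write $\pi(\rho_\varepsilon)\operatorname{div}u_\varepsilon=(S_\varepsilon-\sigma_\varepsilon):\nabla u_\varepsilon$, and pass to the limit with Fatou's inequality. We obtain
$$\mathcal L\Theta\le f:=-\big(\langle\pi(\varrho)\rangle-\pi(\rho)\big)\operatorname{div}u-\mathfrak d .\tag{7.6}$$
We have $0\le\langle\pi(\varrho)\rangle-\pi(\rho)\le\beta\Theta$. By Lemma 2.1(a),
$$\rho f\le C\big(\rho|\operatorname{div}u|+\rho^{1-\gamma}(1+|\nabla u|)^\beta\big)\Theta\quad\text{on }\{\rho>0\}.$$

The limit of the energy inequality gives, for a.e. $t$,
$$\int_\Omega\big(\tfrac12(\rho+\delta)|u|^2+\Pi(\rho)\big)(t)+\int_\Omega\Theta(t)\le E_0+Ct .$$
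The first integral is a convex lower semicontinuous functional of density and momentum, which are weakly continuous in time. Its lower limit at $t=0$ is therefore at least $E_0$. Hence $\operatorname{ess\,lim}_{t\to0}\int_\Omega\Theta=0$.

Since $\Theta=0$ on $\{\rho=0\}$, Lemma 2.2 gives $\Theta=0$. So $\varrho=\rho$ almost surely. Now (7.6) gives $\mathfrak d\le0$, and Lemma 2.1(b) gives $\mathfrak d=0$ and $\langle\Sigma\rangle\in\mathcal S_\delta(\rho,\nabla u)$. The energy inequality follows from Fatou's inequality. The limit is a $\delta$-solution. This proves Proposition 3 and completes the proof of Theorem 1. ∎
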